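\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{mono}{Monotonicity Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Renormalization of smooth unimodal maps]
{Renormalization of smooth unimodal maps\\ with arbitrary combinatorics:\\
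exponential convergence and transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Two infinitely renormalizable $C^9$ unimodal maps with the same even critical
degree and the same combinatorics are shown to have exponentially asymptotic
renormalizations, with no restriction on the periods. Each such combinatorial
class is a Lipschitz submanifold of codimension one. Earlier results required
either analyticity or bounded periods. The proof rests on a form of the Schwarz
Lemma that survives smooth perturbation and does not depend on the
combinatorics. It also shows that monotonicity of entropy in the quadratic
family persists under all $C^{12}$-small perturbations.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Universality beyond analytic maps}

The scaling laws found by Feigenbaum and by Coullet and Tresser are observed in
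smooth families of unimodal maps, and their explanation by renormalization makes
no reference to analyticity. The proofs, however, are complex analytic. For
analytic maps with bounded renormalization periods they are due to Sullivan,
McMullen and Lyubich \cite{S,McM,L2}. Lyubich \cite{L3} removed the bound on the
periods in the quadratic case. Avila and Lyubich \cite{AL} then proved
exponential convergence to the full renormalization horseshoe in every even
degree.

For maps of finite smoothness, the theory has been confined to bounded periods:
see Davie \cite{Da}, de Melo and Pinto \cite{MP}, Avila, Martens and de Melo
\cite{AMM}, and de Faria, de Melo and Pinto \cite{FMP}. A deep renormalization of
a smooth map is a small perturbation of an analytic one, and one has to control
how this perturbation grows under further renormalization. When the periods are
unbounded, a single step involves arbitrarily many iterates, and no such control
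has been available. To our knowledge, it has remained open whether the full
horseshoe attracts smooth maps exponentially, even in degree two. We prove that
it does.

\subsection{Statement of the results}

Fix an even integer $d\ge2$. For $I=[-a,a]$, let $\EE^k(I)$ be the Banach space
of real functions
$$
 f(x)=\Phi(x^d),\quad \Phi\in C^k([0,a^d]),\qquad \|f\|_k=\|\Phi\|_{C^k}.
$$
We call $f$ {\it unimodal} if $\Phi'$ does not vanish. The symmetry is a
normalization: a map $\phi(\psi(x)^d)$, with $\phi$ and $\psi$ diffeomorphisms,
is brought to this form by conjugating with $\psi$.

The map $f$ is {\it renormalizable} with period $p>1$ if there is a symmetric
interval $J$ such that $f^p(J)\subset J$, $f^p(\partial J)\subset\partial J$, and
$J,\dots,f^{p-1}(J)$ have disjoint interiors. It is {\it infinitely
renormalizable} if there are infinitely many such periods $p_1<p_2<\cdots$. Its
renormalizations are then the following self-maps of $[-1,1]$:
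\begin{equation}\label{Rn}
 R^nf(x)=s_n^{-1}f^{p_n}(s_nx),\qquad s_n=f^{p_n}(0).
\end{equation}
Two maps have the same {\it combinatorics} if they have the same kneading
sequence, up to the change of variable $x\mapsto-x$.

\begin{main}
There is $\lambda=\lambda(d)<1$ with the following property. Let
$f:I\to\inter I$ be an infinitely renormalizable unimodal map in $\EE^9(I)$.
\begin{enumerate}
\item If $\tilde f$ is another such map with the same combinatorics, then
$$
 \|R^nf-R^n\tilde f\|_8\le C(f,\tilde f)\,\lambda^n,\qquad n\ge1 .
$$
\item In a neighborhood of $f$ in $\EE^9(I)$, the maps with the combinatorics of
$f$ form the graph of a Lipschitz function over a closed hyperplane.
\end{enumerate}
\end{main}

Taking $\tilde f$ to be a polynomial $x^d+c$, we see that $R^nf$ approaches an
orbit of the horseshoe of \cite{AL} exponentially fast.

The estimate behind this result is uniform over all combinatorics,
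renormalizable or not. It shows that the monotonicity \cite{MT} and the rigidity
\cite{GS,L1} of the real quadratic family are open properties among smooth
families.

\begin{mono}
There is $\eps>0$ with the following property. If
$u:\R\times[-2,2]\to\R$ has $C^{12}$ norm less than $\eps$, then the kneading
sequence of
$$
 x\mapsto x^2+c+u(x,c),
$$
and hence the topological entropy, is a monotone function of $c$. No
non-periodic kneading sequence, other than that of $x^2-2$, occurs for two
different parameters. The same holds for $x^d+c+u(x^d,c)$, with $\eps=\eps(d)$.
\end{mono}

\begin{rem}
The number of derivatives is certainly not optimal, and for bounded periods much
less is needed \cite{MP,FMP}. We do not prove that the graphs in (2) are $C^1$,
and we do not discuss expansion in the transverse direction.
\end{rem}

\subsection{Outline of the proof}

We transfer the contraction theorem of \cite{AL} to smooth maps. Like its proof, ours avoids the
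geometry of any particular combinatorics. It uses a non-expansion
principle that ignores the combinatorics, together with the compactness supplied
by beau bounds. In \cite{AL} that principle is the Schwarz Lemma in a hybrid
class. A class of smooth maps has no complex structure, so we need a substitute.

\medskip
{\it Models.} By compactness, it suffices to work near one polynomial-like map
$P:\Omega\to V$. A smooth map $\eps$-close to $P$ extends to a map
$F:\Omega\to V$ whose complex dilatation is $O(\eps|\Im z|^8)$. Pulling back by
$P$ preserves the size of $\db U$ for a vector field $U$. Pulling back by $F$
creates an error at each step, and along individual orbits these errors may add
up to infinity.

\medskip
{\it Weights} (\S\ref{weights}). We therefore measure $\db U$ in mean square,
against densities that obey a Harnack inequality in the hyperbolic metric of
$V\sm\R$. The inverse branches of $P$ contract this metric strictly, and this
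leaves enough room for the class of densities to be invariant under $F$. By the
Harnack inequality, the error made in one step is at most a small multiple of
the mass that escapes from $\Omega$ in that step. Mass escapes only once, so the
errors are summable however long we iterate.

\medskip
{\it Transversality} (\S\ref{trans}). This bounds the infinitesimal conjugacies
of maps with a periodic critical point, uniformly in the period. It also gives a
fixed cone of directions transverse to all their classes.

\medskip
{\it Straightening} (\S\ref{leaves}). Sliding along these classes, we conjugate a
smooth map to a nearby polynomial-like map by a homeomorphism that is nearly
affine at every scale.

\medskip
{\it Contraction} (\S\ref{conclusion}). Renormalization restricts and rescales
this conjugacy, so it cannot increase its distortion. The contraction proved in
\cite{AL} for polynomial-like maps thus passes to smooth maps.

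\subsection{Comparison with earlier approaches}

Comparing $R^nf$ with an analytic map of the same combinatorics is the strategy
of \cite{MP,AMM}. Guarino, Martens and de Melo \cite{GMM} carried it out for
$C^4$ critical circle maps with unbounded combinatorics. Their Lipschitz estimate
for renormalization analyzes the almost parabolic passage, which is the only
source of long return times on the circle. Unimodal maps have many other sources,
and we analyze none of them.

Asymptotically holomorphic extensions of smooth interval maps were used in
\cite{GSS,CST}. Clark, de Faria and van Strien \cite{CFS} showed that, for deep
renormalizations of bounded type, such extensions expand the hyperbolic metric of
$V\sm\R$. Lemma \ref{inv} carries this comparison one derivative further.

For holomorphic maps, Theorem \ref{key} corresponds to the infinitesimal pullback
argument and the Key Estimate of Avila, Lyubich and de Melo \cite{ALM}. The
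exterior fields of \S\ref{ext} are a version of Lyubich's vertical vectors
\cite{L2}. Fixing the sign of the transversality by an auxiliary parameter in
$[0,1]$ follows Tsujii \cite{T}. Monotonicity for holomorphic perturbations of
the quadratic family belongs to the theory of \cite{DH,L2}. Other families with
holomorphic structure are treated in \cite{LSS}, and power-law families in the
recent preprint \cite{BR}. These results do not cover general smooth
perturbations.

\subsection{Basic notation}

We write $z=x+iy$. A complex function is {\it real} if it commutes with complex
conjugation. Vector fields are identified with functions, and
$G^*U=(DG)^{-1}(U\circ G)$. In \S\S\ref{weights}--\ref{leaves}, the constants
$C,c>0$ depend only on the model $P$. In particular, they never depend on a
period.

\section{Models, kneading, and bounds}\label{prelim}

\subsection{Models}

A {\it model} consists of a real polynomial-like map
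$$
 P:\Omega\to V,\qquad P(z)=\Theta(z^d),
$$
and a symmetric compact interval $I\subset\Omega$. Here $V$ is a Jordan domain
with analytic boundary, symmetric about $\R$, the map $\Theta^{-1}$ is univalent
near $\overline V$, and $P(0)\in\Omega\Subset V$. We require that $\inter I$
contain the real trace of the filled Julia set $K(P)$.

Let $\NN_\eps$ be the $\eps$-ball about $P$ in $\EE^9(I)$. Points of $I$ at a
definite distance from $K(P)$ leave $I$ in bounded time. So for small $\eps$, all
periodic orbits of maps in $\NN_\eps$ lie in a fixed compact subset of $\inter I$.

\subsection{Extension to the plane}\label{extension}

Choose a smooth compactly supported $\omega:\R\to\C$ with
$\omega(-t)=\overline{\omega(t)}$ and $\int t^j\omega(t)\,dt=i^j$ for
$0\le j\le9$. Let $k\in\{8,9\}$. Given $u\in C^k(P(I))$, extend it by a bounded
linear operator to a function supported in a fixed compact subset of $V\cap\R$,
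and set
$$
 Eu(x+iy)=\chi(y)\int u(x+ty)\,\omega(t)\,dt ,
$$
where $\chi$ is an even cutoff with small support, equal to $1$ near $0$. Then
$Eu$ is a real $C^k$ extension of $u$, and $\|Eu\|_{C^k}\le C\|u\|_{C^k}$. It is
supported in a fixed compact set $S\subset V$, which we take to be symmetric and
to contain $\overline\Omega$. The moments of $(1+it)\omega(t)$ of order at most
$8$ vanish, so Taylor's formula gives
\begin{equation}\label{AH}
 |\db Eu|\le C\|u\|_{C^k}|y|^{k-1},\qquad
 |D\db Eu|\le C\|u\|_{C^k}|y|^{k-2}.
\end{equation}

A map $f\in\NN_\eps$ can be written as $f=\psi\circ P$ with
$\|\psi-\id\|_{C^9}\le C\eps$. Put
$$
 \Psi=\id+E(\psi-\id),\qquad F=\Psi\circ P:\Omega\to V .
$$
For small $\eps$, $\Psi$ is a diffeomorphism of $V$ that preserves $S$ and both
components $V^\pm$ of $V\sm\R$, and $|\Im\Psi|$ is comparable to $|y|$.

\subsection{Kneading theory}

A unimodal map is {\it superstable} if $0$ is periodic. If $p$ is its least
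period and $c_j=f^j(0)$, let
\begin{equation}\label{nu}
 \nu_f(w)=\sum_{j=0}^{p-1}\frac{w(c_j)}{Df^j(c_1)}
 =\frac{\partial_t(f+tw)^p(0)|_{t=0}}{Df^{p-1}(c_1)} .
\end{equation}
We will use three known facts.

\smallskip\noindent
(K1) If $f_t$ is a $C^1$ path and $\nu_{f_t}(\partial_tf_t)>0$ whenever $f_t$ is
superstable, then the kneading sequence is monotone in $t$. The direction depends
only on whether $0$ is a maximum or a minimum \cite{MT,T}.

\smallskip\noindent
(K2) Along a continuous path in $\EE^9$, every admissible kneading sequence
between those of the endpoints occurs. If the kneading sequence is not constant,
the path contains a superstable map \cite{MT,MvS}.

\smallskip\noindent
(K3) Suppose that $f$ is infinitely renormalizable. Alternatively, suppose that
$f$ has negative Schwarzian derivative, a bounded critical orbit, and a
non-periodic kneading sequence other than that of a full map. Then the kneading
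sequence is not constant on any neighborhood of $f$ in $\EE^9$.

\smallskip\noindent
Since analytic maps are dense in $\EE^9$, (K3) follows from the fact that these
classes have codimension one among analytic maps. See \cite{Ko} and
\cite[Theorem A]{ALM} for $d=2$, and \cite{Cl} for all even $d$.

\subsection{Bounds and contraction}

Let $f\in\EE^9$ be infinitely renormalizable. Let $p=p_n$, and let $J$ be the
corresponding periodic interval.

\begin{thm}[Real bounds; \cite{S}, {\cite[Ch.~VI]{MvS}}]\label{real}
There are $\delta>0$ and $\theta<1$, depending only on $d$, such that the
following holds for large $n$. There are intervals $T_j\ni f^j(0)$,
$1\le j\le p$, with $T_p=T:=(1+\delta)J$, such that the maps $f^{p-j}:T_j\to T$
are diffeomorphisms with uniformly bounded distortion, and
$\sum_j|T_j|\le C(f)\theta^n$. Moreover, $|s_n|$ is comparable to $|J|$.
\end{thm}

\begin{thm}[Complex bounds; \cite{LvS,LY}, and \cite{CST} for smooth maps]
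\label{complex}
Every $C^0$ limit of the sequence $R^nf$ extends to a real polynomial-like map
of degree $d$ with connected Julia set.
\end{thm}

\begin{thm}[{\cite[\S\S4--6]{AL}}, with the rigidity theorems of
\cite{GS,L1,KSS}]\label{ALthm}
There is $\lambda_0=\lambda_0(d)<1$ with the following property. Let $g$ and
$\tilde g$ be real infinitely renormalizable unicritical polynomial-like maps of
degree $d$, with the same combinatorics and with fundamental annuli of modulus at
least $\mu$. Then
$$
 \|R^kg-R^k\tilde g\|_{C^0([-1,1])}\le C(\mu)\lambda_0^k .
$$
\end{thm}

\section{Weights and the Schwarz Lemma}\label{weights}

\subsection{Weights}

Fix a model. Let $\rho|dz|$ be the hyperbolic metric of curvature $-1$ on $V^+$
and on $V^-$. The symbols $\dist$ and $\nabla$ refer to this metric. Mapping $V$
symmetrically onto a strip, one sees that $\rho=\sigma/|y|$, where $\sigma$ is
smooth and positive on $V$, even in $y$, and equal to $1$ on $\R$. Fix
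$z_0\in V^+\sm\overline\Omega$. Then
\begin{equation}\label{dist}
 \dist(z,z_0)\le\log(1/y)+C,\qquad z\in S\cap V^+ .
\end{equation}

A {\it weight} is a finite measure $m=W\rho^2\,dx\,dy$ on $V$, symmetric about
$\R$, such that $\log W$ is $5$-Lipschitz on $V^+$ in the hyperbolic metric. A
countable sum of weights is a weight if its mass is finite.

\begin{lemma}\label{harnack}
\begin{enumerate}
\item Every weight satisfies $W\rho^2\le C|y|^{-7}\,m(V\sm\Omega)$ on $S$.
\item For $a\in I$ and $r>0$, there is a weight of mass at most $Cr^2$ with
$W\rho^2\ge1$ on $\Omega\cap\{|z-a|<r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $V\sm\Omega$ contains a fixed ball about $z_0$, so
$W(z_0)\le Cm(V\sm\Omega)$. By (\ref{dist}), $W\le C|y|^{-5}W(z_0)$ on $S$.

(2) For small $r$, take $W=Cr^2e^{-2\dist(z,a+ir)}$ on $V^+$. Its mass is a fixed
multiple of $r^2$, and $\dist(z,a+ir)\le\log(r/y)+C$ on the half-disk. For the
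remaining $r$, take $W=Ce^{-2\dist(z,z_0)}$.
\end{proof}

\subsection{Invariance}

For a weight $m$, let $m'=F_*(m|\Omega)$.

\begin{lemma}\label{inv}
If $\eps$ is small and $f\in\NN_\eps$, then $m'$ is a weight for every weight
$m$.
\end{lemma}

\begin{proof}
Let $\gamma$ be one of the $d$ inverse branches of $P$ on $V^+$. Since $P$ is
real, $\gamma$ is a univalent map into $V^+$ or into $V^-$, and it is not onto.
Let $\kappa<1$ be the hyperbolic norm of its derivative. Pick's inequality
$|a_2|\le2|a_1|(1-|a_1|)$, for univalent self-maps $a_1z+a_2z^2+\cdots$ of the
unit disk, says that
$$
 |\nabla\log\kappa|\le2(1-\kappa).
$$
Hence $|\nabla\log(1-\kappa)|\le2$, and (\ref{dist}) gives $1-\kappa\ge cy^2$ on
$S\cap V^+$.

The hyperbolic density of $P_*(m|\Omega)$ is
$W_1=\sum_\gamma(W\circ\gamma)\kappa^2$. The logarithm of each term has gradient
at most $5\kappa+4(1-\kappa)=5-(1-\kappa)$. Therefore
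\begin{equation}\label{room}
 |\nabla\log W_1|\le5-cy^2\,\mathbf 1_S .
\end{equation}

We now estimate the effect of $\Psi$. Consider
$$
 h=\log\frac{(\rho\circ\Psi)\,|\Psi_z|}{\rho}
 =\log\frac{\sigma\circ\Psi}{\sigma}+\log|\Psi_z|-\log\frac{\Im\Psi}{y}.
$$
This function is supported in $S$, and its Euclidean $C^2$ norm is $O(\eps)$. It
is even in $y$. It vanishes on $\R$, where $\sigma=1$ and
$\Psi_z=\partial_y\Im\Psi$. Thus $|h|+|\nabla h|\le C\eps y^2$.

The singular values of $D\Psi$ in the hyperbolic metric are
$e^h(1\pm|\Psi_{\bar z}/\Psi_z|)$. By (\ref{AH}) they equal $1+O(\eps y^2)$, and
their product $\mathcal J$ satisfies $|\nabla\log\mathcal J|\le C\eps y^2$. The
hyperbolic density $W'$ of $m'$ is given by $W'\circ\Psi=W_1/\mathcal J$. So on
$S$,
$$
 |\nabla\log W'|\circ\Psi\le(5-cy^2+C\eps y^2)(1+C\eps y^2)\le5
$$
for small $\eps$. Outside $S$ we have $W'=W_1$, and (\ref{room}) applies.
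\end{proof}

\subsection{The Schwarz Lemma}

The next inequality says that pulling back does not increase $\db U$, up to an
error proportional to the escaping mass.

\begin{lemma}\label{schwarz}
Let $f\in\NN_\eps$ with $\eps$ small. Let $U$ be a Lipschitz vector field on $\C$
that is holomorphic outside $\overline\Omega$ and tends to $0$ at $\infty$. Let
$u\in C^8(P(I))$, let $Z$ be holomorphic on $V$, and let $\tau\in[0,1]$. Put
$$
 Y=\tau\Psi^*U-Z-Eu,\qquad N=\|\db U\|_{L^2(\C)},\qquad M=\|u\|_{C^8}.
$$
Then for every weight $m$,
$$
 \int_\Omega|\db(P^*Y)|^2\,dm\le\int|\db U|^2\,dm'
 +C\,m'(V\sm\Omega)\,(\eps N^2+MN+M^2).
$$
\end{lemma}

\begin{proof}
The field $X=\Psi^*U$ satisfies $U\circ\Psi=\Psi_zX+\Psi_{\bar z}\overline X$.
Applying $\db$ gives
$$
 \Psi_zX_{\bar z}=(U_{\bar z}\circ\Psi)\overline{\Psi_z}
 +(U_z\circ\Psi)\Psi_{\bar z}-\Psi_{\bar z}\overline{X_z}
 -\Psi_{z\bar z}X-\Psi_{\bar z\bar z}\overline X .
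$$
Let $H=|DU|+|U|$. By (\ref{AH}), almost everywhere on $V$,
$$
 |\db Y|\circ\Psi^{-1}\le|\db U|+C|y|^7\,\mathbf 1_S\,(\eps H+M),
$$
and hence
$$
 |\db Y|^2\circ\Psi^{-1}\le|\db U|^2+C|y|^7\,\mathbf 1_S\,(\eps H^2+MH+M^2).
$$
We integrate this against $m'$. Since $|\db(P^*Y)|=|\db Y|\circ P$, the left side
becomes the integral to be estimated. By Lemmas \ref{inv} and \ref{harnack}, the
measure $|y|^7\mathbf 1_S\,m'$ is at most $Cm'(V\sm\Omega)$ times Lebesgue
measure on $S$. Finally, $U$ is the Cauchy transform of $\db U$ and the Beurling
transform is an isometry of $L^2$, so
\begin{equation}\label{cauchy}
 \|H\|_{L^2(V)}\le CN .
\end{equation}
The lemma follows.
\end{proof}

\section{From the Schwarz Lemma to transversality}\label{trans}

\subsection{Exterior fields}\label{ext}

Let $\OO$ be the Banach space, with the supremum norm, of real vector fields $A$
on $\C\sm\Omega$ that are continuous, holomorphic in the interior, tend to $0$ at
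$\infty$, and satisfy $A(\zeta z)=\zeta A(z)$ whenever $\zeta^d=1$. It contains
$z^{1-d}$.

For $A\in\OO$, the field $P^*A$ is holomorphic in a fixed neighborhood of
$\partial\Omega$ and has the same symmetries. Cauchy's formula splits it as
$\TT A$ plus a field holomorphic near $\overline\Omega$, where $\TT A\in\OO$ is
holomorphic in a fixed neighborhood of $\C\sm\Omega$. The operator $\TT$ is
therefore compact. For $\tau\in[0,1]$, let
$$
 \VV_\tau=\{A\in\OO:\ A-\tau\TT A\in\R\,z^{1-d}\}.
$$
This is the kernel of a Fredholm operator $\OO\to\OO/\R z^{1-d}$ of index one. In
particular, $\VV_\tau\ne0$ and $\VV_0=\R z^{1-d}$.

A field $A\in\VV_\tau$ is holomorphic near $\C\sm\Omega$, and $\tau P^*A-A$
extends over $\overline\Omega$ with a multiple of $z^{1-d}$ as its only singular
part. Multiplying by $P'$ gives a holomorphic function of $z^d$. So there is a
real function $Z_A$, holomorphic near $\overline V$ and depending continuously on
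$(\tau,A)$, such that
\begin{equation}\label{ZA}
 \tau A\circ P-P'A=Z_A\circ P\quad\text{near }\partial\Omega .
\end{equation}

\subsection{The Key Estimate}

For a superstable map $f$ of period $p$, let
$$
 \nu_f^\tau(w)=\sum_{j=0}^{p-1}\frac{\tau^jw(c_j)}{Df^j(c_1)},
$$
so that $\nu^1_f=\nu_f$. Solving backwards along the critical orbit, we see that
$\nu_f^\tau(w)=0$ exactly when there is a function $v$ on that orbit with
\begin{equation}\label{coh}
 \tau\,v\circ f-f'v=w,\qquad v(0)=0 .
\end{equation}
If $f=\psi\circ P\in\NN_\eps$, then every $w\in\EE^8(I)$ has the form
$(\psi'u)\circ P$, with $\|u\|_{C^8}$ comparable to $\|w\|_8$. For
$A\in\VV_\tau$, let $w_A^f=(\psi'Z_A)\circ P$.

\begin{thm}\label{key}
Let $\eps$ be small, let $f\in\NN_\eps$ be superstable, and let $w\in\EE^8(I)$.
\begin{enumerate}
\item If $A\in\VV_\tau$ and $\nu^\tau_f(w_A^f+w)=0$, then
$\|A\|_{L^2(V\sm\Omega)}\le C\|w\|_8$.
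\item If $\nu_f(w)=0$, then there is $v:I\to\R$ with $v(0)=0$ and
$v\circ f-f'v=w$ on $I\cap f^{-1}(I)$, such that $|v|\le C\|w\|_8$ and
\begin{equation}\label{zyg}
 |v((1-r)a+rb)-(1-r)v(a)-rv(b)|\le C\|w\|_8\,|b-a|
\end{equation}
for all $a,b\in I$ and $r\in[0,1]$.
\end{enumerate}
\end{thm}

\begin{proof}
We work under the hypothesis of (1). That of (2) is the case $\tau=1$, $A=0$.
Write $w=(\psi'u)\circ P$ and $M=\|u\|_{C^8}$. Let $v_0$ solve (\ref{coh}) on the
critical orbit, with right side $w_A^f+w$.

\smallskip
{\it The pullbacks.} Choose a smooth real vector field $U_0$ that equals $A$ near
$\C\sm\Omega$ and equals $v_0$ on the critical orbit. Adding
$2iy\,\chi(y)\,\db U_0(x)$, for a cutoff $\chi$ with small support, we arrange
that $\db U_0=0$ on $\R$. We have no control on the size of $U_0$. Define
$$
 Y_n=\tau\Psi^*U_n-Z_A-Eu,\qquad
 U_{n+1}=\begin{cases}P^*Y_n&\text{on }\Omega,\\
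 A&\text{on }\C\sm\Omega.\end{cases}
$$
By induction, each $U_n$ is Lipschitz and equals $v_0$ on the critical orbit.
Indeed, the two formulas agree near $\partial\Omega$ by (\ref{ZA}). Equation
(\ref{coh}) at $0$ says that $Y_n(P(0))=0$, so $(Y_n\circ P)/P'$ is Lipschitz and
vanishes at $0$. At the other points of the orbit, (\ref{coh}) says that
$U_{n+1}=v_0$.

\smallskip
{\it Summing the errors.} Let $N_n=\|\db U_n\|_{L^2(\C)}$ and
$B(N)=\eps N^2+MN+M^2$. Given a weight $m=m_0$, put $m_{j+1}=m_j'$ and
$e_j=m_j(V\sm\Omega)$. Since $m_{j+1}(V)=m_j(V)-e_j$, we have
$\sum e_j\le m(V)$. Applying Lemma \ref{schwarz} $n$ times, we get
\begin{equation}\label{sum}
 \int|\db U_n|^2\,dm\le\int|\db U_0|^2\,dm_n+C\sum_{j=1}^ne_j\,B(N_{n-j}).
\end{equation}
The first term on the right tends to $0$. Indeed, $\db U_0$ is continuous, is
supported in $S$ and vanishes on $\R$, while Lemma \ref{harnack}(1) gives
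$m_n(S\cap\{|y|\ge\eta\})\le C\eta^{-7}e_n\to0$ for each $\eta>0$.

First take for $m$ a fixed weight with $W\rho^2\ge1$ on $\Omega$. For small
$\eps$, (\ref{sum}) gives
$$
 N_n^2\le o(1)+\tfrac12\max_{j<n}N_j^2+CM^2,
$$
so $N:=\limsup N_n$ is finite. Since $\sum e_j$ converges, we may take the upper
limit in (\ref{sum}). This gives $N^2\le CB(N)$, and hence $N\le CM$ for small
$\eps$. As $U_n=A$ outside $\Omega$, (1) follows from (\ref{cauchy}). Returning
to (\ref{sum}) with an arbitrary weight and using the Cauchy--Schwarz inequality,
we also obtain
\begin{equation}\label{all}
 \limsup_{n\to\infty}\int|\db U_n|\,dm\le CM\,m(V).
\end{equation}

\smallskip
{\it Restriction to the line.} Now let $\tau=1$ and $A=0$. Put $\xi=(1-r)a+rb$
and $\ell=|b-a|$. By Cauchy's formula,
$$
 |U_n(\xi)-(1-r)U_n(a)-rU_n(b)|\le\frac1\pi\int_\Omega|\db U_n|\,|q|\,dx\,dy,
 \qquad q=\frac1{z-\xi}-\frac{1-r}{z-a}-\frac r{z-b}.
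$$
For $|z-\xi|\le2\ell$ we bound the three terms of $q$ separately. For
$|z-\xi|\ge2\ell$ we have $|q|\le C\ell^2|z-\xi|^{-3}$. Apply Lemma
\ref{harnack}(2) to the disks of radii $2^j\ell$, $j\in\mathbb Z$, about the
three poles, and sum the resulting weights with the coefficients given by these
bounds. We find that $|q|\,dx\,dy$ is dominated on $\Omega$ by a weight of mass
at most $C\ell\sum_j2^{-|j|}$. In the same way, $|z-\xi|^{-1}dx\,dy$ is dominated
on $\Omega$ by a weight of bounded mass.

By (\ref{all}), the functions $U_n|I$ satisfy both bounds of (2) in the upper
limit. Define $v(x)$ by applying a fixed Banach limit to the sequence $U_n(x)$.
It inherits these bounds. It solves the equation because
$U_n\circ f-f'U_{n+1}=w$ on $I$ and a Banach limit is shift invariant.
\end{proof}

\subsection{A transverse cone}

\begin{thm}\label{cone}
For every model there are $\eps>0$, $C>0$ and a real holomorphic function $w_0$
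of $z^d$, defined near $\overline\Omega$, such that every superstable
$f\in\NN_\eps$ satisfies
\begin{equation}\label{coneq}
 \nu_f(w_0)>0,\qquad|\nu_f(w)|\le C\|w\|_8\,\nu_f(w_0)\quad
 \text{for all }w\in\EE^8(I).
\end{equation}
If $P(z)=z^d+c$ and $V$ is a large disk, one can take $w_0=1$.
\end{thm}

\begin{proof}
We may assume that $\NN_\eps$ contains a superstable map $f$. By Theorem
\ref{key}(1) with $w=0$, the linear functional $A\mapsto\nu_f^\tau(w_A^f)$ is
injective on $\VV_\tau$. So each $\VV_\tau$ is a line. The Fredholm operators
defining these lines are then onto, and we can choose generators
$A_\tau\in\VV_\tau$ continuously, starting from $A_0=-z^{1-d}/(d\,\Theta'(0))$.

For every superstable $f\in\NN_\eps$, the function
$\tau\mapsto\nu_f^\tau(w^f_{A_\tau})$ is continuous and never zero. At $\tau=0$
it equals $\psi'(P(0))>0$. Hence $\nu_f(w^f_{A_1})>0$.

Given $w$, let $t=\nu_f(w)/\nu_f(w^f_{A_1})$. Theorem \ref{key}(1), with
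$A=-tA_1$, gives $|t|\le C\|w\|_8$. This is (\ref{coneq}) with $w^f_{A_1}$ in
place of $w_0$. Let $w_0=Z_{A_1}\circ P$. Since $\|w_0-w^f_{A_1}\|_8\le C\eps$,
we have $\nu_f(w_0)\ge\frac12\nu_f(w^f_{A_1})$ after decreasing $\eps$, and
(\ref{coneq}) follows.

For $P=z^d+c$, take $A_\tau=-\sum_{k\ge1}\tau^{k-1}/(P^k)'$. This field satisfies
$\tau A_\tau\circ P-P'A_\tau=1$, so it lies in $\VV_\tau$ and $Z_{A_\tau}=1$.
\end{proof}

\section{Monotonicity and straightening}\label{leaves}

\subsection{Kneading classes as graphs}

\begin{lemma}\label{graph}
Let $\NN\subset\EE^9$ be a ball of unimodal maps whose kneading sequences are
defined. Suppose that (\ref{coneq}) holds for some $w_0\in\EE^9$ and all
superstable maps in $\NN$. Consider the open cone
$\Gamma=\{tw_0+w:\ t>C\|w\|_9\}$.
\begin{enumerate}
\item The kneading sequence is monotone along paths in $\NN$ with velocity in
$\Gamma$.
\item If $g,\tilde g\in\NN$ have the same kneading sequence and
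$\tilde g-g\in\Gamma$, then all maps near $(g+\tilde g)/2$ have that kneading
sequence.
\item If $f\in\NN$ is infinitely renormalizable, then near $f$ its kneading class
is a Lipschitz graph over a closed hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
All the functionals $\nu_g$ are positive on $\Gamma$, so (1) follows from (K1).
If $g'$ is near the midpoint, then $g'-g$ and $\tilde g-g'$ lie in $\Gamma$, so
(2) follows from (1).

By (2) and (K3), no two maps in the class of $f$ differ by a vector of $\Gamma$.
Let $H$ be a closed hyperplane complementary to $w_0$, and let $\delta>0$ be
small. The kneading sequences of $f\pm\delta w_0$ lie strictly on opposite sides
of that of $f$. By (1), so do those of $f+w\pm2\delta w_0$ for all small
$w\in H$. By (K2), some map $f+w+t(w)w_0$ with $|t(w)|<2\delta$ is in the class
of $f$. Since differences within the class avoid $\Gamma$, the number $t(w)$ is
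unique and $|t(w)-t(w')|\le C\|w-w'\|_9$.
\end{proof}

\begin{proof}[Proof of the Monotonicity Theorem]
First let $f_c(x)=x^d+c+u(x^d,c)$, with $u$ small in $C^{10}$. Each $z^d+c$ with
$|c|\le2$ is a model, with $I=[-3,3]$ and $V$ a large disk. An orbit that leaves
$I$ tends to $+\infty$. Accordingly, for all nearby maps in $\EE^9(I)$ we
continue the kneading sequence by the symbol $+$ once the critical orbit has left
$I$.

By compactness, (\ref{coneq}) holds with $w_0=1$ and a single constant $C$ on a
uniform neighborhood of these models. If $u$ is small, the path $f_c$ lies in
that neighborhood and $\partial_cf_c\in\Gamma$. Lemma \ref{graph}(1) gives
monotonicity of the kneading sequence, and the entropy is a monotone function of
that sequence \cite{MT}.

If a kneading sequence occurs twice, it occurs on an interval of parameters. By
Lemma \ref{graph}(2), its class then has interior. The maps in question have
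negative Schwarzian derivative, so by (K3) the sequence is periodic or is that of
the full map.

Now let $f_c(x)=x^2+c+u(x,c)$, with $u$ small in $C^{12}$, and let $a(c)$ be the
critical point. By Taylor's formula, $f_c(x)=f_c(a(c))+\psi_c(x)^2$, where
$\psi_c(x)$ is $C^{10}$-close to $x$ for $|x|\le20$, $|c|\le2$. The conjugate
$\psi_c\circ f_c\circ\psi_c^{-1}(x)=\psi_c(x^2+f_c(a(c)))$ has the form already
treated.
\end{proof}

\subsection{Straightening}

An increasing map $h$, defined on a subset of $\R$, is {\it $\eta$-straight} if
$$
 \left|\frac{h(x)-h(a)}{h(b)-h(a)}-\frac{x-a}{b-a}\right|\le\eta
 \qquad\text{whenever }a<x<b .
$$
This property survives restriction and affine rescaling. The {\it core} of a
unimodal map is the interval bounded by $c_1$ and $c_2$. If the map is infinitely
renormalizable, then $0$ and $c_3$ lie in the interior of the core, so the core
is invariant, and this persists under small perturbations.

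\begin{thm}\label{straight}
For every model there is $\eps_1>0$ with the following property. Let
$f,g\in\NN_{\eps_1}$, where $f$ is infinitely renormalizable and has negative
Schwarzian derivative. Let $\eta=\|f-g\|_8$. Then there is $t$ with
$|t|\le C\eta$ such that $f$ and $g+tw_0$ are conjugate on their cores by a
$C\eta$-straight homeomorphism fixing $0$.
\end{thm}

\begin{proof}
By (K2) and (K3), there are superstable maps $f_k\to f$ in $\EE^9(I)$. Fix a
large $k$, let $p$ be the period of $f_k$, and let $\eta_k=\|f_k-g\|_8$. We look
for a path
$$
 G_s=f_k+s(g-f_k)+t(s)w_0,\qquad0\le s\le1,\quad t(0)=0,
$$
of superstable maps of period $p$. By (\ref{nu}), (\ref{coneq}) and the Implicit
Function Theorem, it can be continued locally, and $|t'(s)|\le C\eta_k$. So if
$\eps_1$ is small, the path stays in $\NN_{\eps/2}$ and has a limit at the end of
any interval of existence.

The limit map is superstable, with critical orbit in $\inter I$. Its period is
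still $p$, because its superattracting cycle persists and attracts the critical
point of every nearby map. Hence the path exists on $[0,1]$. Its velocity lies in
the kernel of $\nu_{G_s}$ and has $\EE^8$ norm at most $C\eta_k$. Let $v_s$ be
the corresponding function given by Theorem \ref{key}(2).

Let $X_s$ be the set of points in the core of $G_s$ whose orbit contains $0$.
Such a point is a simple root of $G_s^j(x)=0$, where $j$ is the first hitting
time, so it has a unique local continuation in $s$. By uniqueness, two such
points never collide. The endpoints of the core are among them, so none leaves
the core. Thus $X_s$ moves with $s$, preserving the order and the dynamics.

The velocities of these points satisfy the same equation as $v_s$, and the point
$0$ does not move. By induction on $j$, the velocity of $x\in X_s$ is $v_s(x)$.
By (\ref{zyg}), each ratio $(x-a)/(b-a)$ with $a<x<b$ in $X_s$ changes with speed
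at most $C\eta_k$. So the resulting conjugacy $h_k:X_0\to X_1$ is
$C\eta_k$-straight.

Also by (\ref{zyg}), the slopes of the chords of $v_s$ over two nested intervals,
whose lengths differ by a factor of at most two, differ by at most $C\eta_k$.
Chaining from $[a,b]$ to $I$ gives
$$
 |v_s(a)-v_s(b)|\le C|a-b|\log\frac{2|I|}{|a-b|}.
$$
Integrating in $s$, we see that $h_k$ and $h_k^{-1}$ are H\"older, uniformly in
$k$.

The map $f$ has neither wandering intervals nor periodic attractors in its core
\cite{MvS}, so the preimages of $0$ are dense there. Each of them persists under
perturbation. Hence the domains of the $h_k$ become dense in the core of $f$.
Along a subsequence, the numbers $t(1)$ converge and the $h_k$ converge to the
required homeomorphism.
\end{proof}

\section{From beau bounds to exponential convergence}\label{conclusion}

\subsection{Reduction to a model}

Let $f$ be as in the Main Theorem. Constants may now depend on $f$. The following
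consequence of the bounds is of a familiar kind (compare \cite{MP,AMM}). It is
proved in Appendix \ref{app}.

\begin{lemma}\label{approx}
Every sequence of integers tending to infinity has a subsequence along which the
following holds. There are a model $P:\Omega\to V$, with interval $I_P$, and real
polynomials $P_n$ in $z^d$, such that
\begin{enumerate}
\item $P_n\to P$ uniformly near $\overline\Omega$;
\item formula (\ref{Rn}) defines $R^nf$ on $I_P$, where it has negative
Schwarzian derivative and satisfies $\|R^nf-P_n\|_9\le C\theta^n$.
\end{enumerate}
\end{lemma}

\begin{thm}\label{shadow}
There are $C,\mu>0$ with the following property. For every large $n$ there is a
real unicritical polynomial-like map $g_n$ of degree $d$, with a fundamental
annulus of modulus at least $\mu$ and with the combinatorics of $R^nf$, such that
$$
 \|R^{n+k}f-R^kg_n\|_{C^0([-1,1])}\le C\theta^n\qquad\text{for all }k\ge1 .
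$$
\end{thm}

\begin{proof}
It suffices to show that every sequence of $n$'s has a subsequence along which
this holds for some $C$ and $\mu$. Take the one given by Lemma \ref{approx}, and
apply Theorem \ref{straight} to $R^nf$ and $P_n$. We obtain $g_n=P_n+t_nw_0$ with
$t_n\to0$, and a $C\theta^n$-straight conjugacy $h$ from $R^nf$ to $g_n$ on the
cores. Since $g_n\to P$ near $\overline\Omega$, the maps $g_n$ are
polynomial-like with moduli bounded below.

Let $s=s_{n+k}/s_n$. This is a closest return of the critical point of $R^nf$, so
$[-|s|,|s|]$ lies in the core. On this interval $h$ is odd, since it conjugates
two even maps. Hence $\hat h(x)=h(sx)/h(s)$ is a $C\theta^n$-straight
homeomorphism of $[-1,1]$, and so $|\hat h-\id|\le C\theta^n$. It conjugates
$R^{n+k}f$ to $R^kg_n$. The maps $R^{n+k}f$ are uniformly Lipschitz by Lemma
\ref{approx}, and the estimate follows.
\end{proof}

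\subsection{Proof of the Main Theorem}

(1) Let $g_n$ and $\tilde g_n$ be given by Theorem \ref{shadow} for $f$ and
$\tilde f$. They have the same combinatorics, so Theorem \ref{ALthm} gives
$$
 \|R^{n+k}f-R^{n+k}\tilde f\|_0\le C(\theta^n+\lambda_0^k).
$$
Taking $k=n$ and $k=n+1$ gives exponential convergence in $\EE^0$, at a rate that
depends only on $d$. By Lemma \ref{approx}, both sequences are bounded in
$\EE^9$. Interpolation gives exponential convergence in $\EE^8$.

\smallskip
(2) By Lemma \ref{graph}(3), it is enough to verify (\ref{coneq}) near $f$. Use
Lemma \ref{approx} to fix a model $P$ and an index $n$ such that
$R^nf\in\NN_{\eps/2}$, with $\eps$ and $w_0$ as in Theorem \ref{cone}. Let
$p=p_n$ and $s=s_n$, and let $J$ be the periodic interval. For $g$ near $f$,
define
$$
 \RR g(x)=s^{-1}g^p(sx),\qquad w^g=\partial_t\RR(g+tw)|_{t=0},\qquad x\in I_P .
$$
Then $\RR g\in\NN_\eps$ and $\|w^g\|_8\le C\|w\|_8$.

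Choose a symmetric interval $J'\subset I_P\cap s^{-1}\inter J$ that contains
$[-1,1]$ in its interior. Every $g$ near $f$ is renormalizable with period $p$,
and the critical orbit of $\RR g$ stays in $J'$. If $g$ is superstable, then so
is $\RR g$, and (\ref{nu}) gives
\begin{equation}\label{chain}
 \nu_g(w)=\frac{s}{Dg^{p-1}(g(0))}\,\nu_{\RR g}(w^g).
\end{equation}
The factor in front has constant sign near $f$.

If $w$ is supported in $\inter J$, then $w^f(x)=s^{-1}Df^{p-1}(f(sx))\,w(sx)$ on
$J'$. So there is $w\in\EE^8$ with $w^f=w_0$ on $J'$. Let $w_1\in\EE^9$ be a
close approximation of it. For $g$ near $f$, the difference $w_1^g-w_0$ is small
in $\EE^8(J')$, and therefore agrees on $J'$ with a small element of
$\EE^8(I_P)$. Theorem \ref{cone} now gives
$\nu_{\RR g}(w_1^g)\ge\frac12\nu_{\RR g}(w_0)$. Together with (\ref{chain}), this
proves (\ref{coneq}) near $f$, with $w_1$ or $-w_1$ as the transverse direction.
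\qed

\appendix

\section{Polynomial approximation of deep renormalizations}\label{app}

We prove Lemma \ref{approx}. Write $f=\Phi\circ Q$ with $Q(x)=x^d$, and extend
$\Phi$ to a $C^9$ diffeomorphism of $\R$. We use the notation of Theorem
\ref{real}. For an interval $T$, let $\C_T=(\C\sm\R)\cup\inter T$.

\subsection{Separating the smooth part}

For $1\le j\le p$, let $L_j:\Phi^{-1}(T_j)\to T_j$ be the affine map that agrees
with $\Phi$ at the endpoints, and write $\Phi=\phi_j\circ L_j$. After rescaling
$T_j$ to unit length, $\phi_j$ is $O(|T_j|)$-close to the identity in $C^9$.
Define diffeomorphisms $H_j:T_j\to T$ and $\hat\phi_j:T\to T$ by
$$
 H_p=\id,\qquad H_j=H_{j+1}\circ L_{j+1}\circ Q,\qquad
 \hat\phi_j=H_j\circ\phi_j\circ H_j^{-1}.
$$
Then
\begin{equation}\label{factor}
 f^{p-j}|T_j=\hat\phi_p\circ\dots\circ\hat\phi_{j+1}\circ H_j,\qquad
 f^p|f^{-1}(T_1)=\hat\phi_p\circ\dots\circ\hat\phi_1\circ H_1\circ L_1\circ Q .
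\end{equation}
Each $H_j^{-1}$ is a composition of real affine maps and $d$-th roots, so it
extends univalently to $\C_T$.

Let $T'=(1+\delta/3)J$ and $T''=(1+2\delta/3)J$. We measure maps of $T$ after
rescaling it to unit length. We claim that for large $n$,
\begin{equation}\label{small}
 \|\hat\phi_j-\id\|_{C^9(T'')}\le C|T_j|,\qquad1\le j\le p .
\end{equation}

Suppose this holds for all indices larger than $j$. Since $\sum|T_i|\to0$, the
map $\hat\phi_p\circ\dots\circ\hat\phi_{j+1}$ is close to the identity on $T'$,
and the image of $T'$ contains $J$. By (\ref{factor}) and bounded distortion,
$H_j^{-1}(T')$ occupies a definite part of $T_j$. This part does not depend on
the constant in (\ref{small}).

By Koebe's theorem, the rescaled map $H_j^{-1}$ therefore has bounded derivatives
of every order, and first derivative bounded away from $0$, on a definite
neighborhood of $T''$. Conjugating $\phi_j$ by it gives (\ref{small}) for $j$,
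which completes the induction.

Rescaling (\ref{factor}) by $s_n$, we obtain
$$
 R^nf=\psi_n\circ P_n,\qquad P_n(z)=\Theta_n(z^d),\qquad
 \|\psi_n-\id\|_{C^9(T'/s_n)}\le C\theta^n .
$$
Here $\Theta_n$ is a real polynomial, and $\Theta_n^{-1}$ has a univalent branch
on $\C_{T/s_n}$.

\subsection{Passing to the limit}

The intervals $T/s_n$ have bounded length. Since $f^p(J)$ contains half of $J$,
bounded distortion shows that $|Q(J)|$ is comparable to $|T_1|$. So the rescaled
branches $\Theta_n^{-1}$ form a normal family with non-constant limits.

Pass to a subsequence along which $J/s_n$ and $T'/s_n$ converge to intervals
$J_*\Subset T_*'$, and $\Theta_n^{-1}$ converges to a univalent map
$\Theta^{-1}$. Then $R^nf\to P=\Theta\circ Q$ near $J_*$. By Theorem
\ref{complex}, $P$ has a real polynomial-like extension with connected Julia set.

By the Straightening Theorem \cite{DH}, $K(P)\cap\R$ is a symmetric interval, and
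its left endpoint is the only negative fixed point in it. The left endpoint of
$J_*$ is fixed by $P$. Hence $K(P)\cap\R\subset J_*$, and so
$K(P)\subset\C_{T'_*}$.

We can therefore choose a representative $P:\Omega\to V$ with analytic boundaries
and $\overline V\subset\C_{T_*'}$. By analytic continuation,
$\Omega=Q^{-1}(\Theta^{-1}(V))$. Together with a symmetric interval
$I_P\subset\Omega$ slightly larger than $K(P)\cap\R$, this is a model. Since
$\Theta_n^{-1}\to\Theta^{-1}$ near $\overline V$, we have $P_n\to P$ near
$\overline\Omega$. Since $P(I_P)\Subset T_*'$, the formula
$R^nf=\psi_n\circ P_n$ holds on $I_P$ and gives $\|R^nf-P_n\|_9\le C\theta^n$.

Finally, $\Theta^{-1}$ is real and univalent on a slit plane, so $\Theta$ has
non-positive Schwarzian derivative. That of $Q$ is $-(d^2-1)/(2x^2)$. Since
$\psi_n\circ\Theta_n\to\Theta$ in $C^3$, the Schwarzian derivative of $R^nf$ is
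negative on $I_P\sm\{0\}$ for large $n$. \qed

\end{document}
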